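# Square packing in convex regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the order of the wasted area when unit squares are packed into a convex region of arbitrary shape. It is an upper bound for every region. It is sharp for most dilates of the region, unless the region is close to a slightly skewed rectangle. This exception is genuine: a slightly skewed square wastes much less than a square. The results settle three conjectures of Bui on trapezoids, one of them after a correction.

## 1 Introduction

For a bounded plane region $K$, let $W(K)$ be its area minus the largest number of non-overlapping unit squares that fit inside it. The squares may be rotated freely.

For a square of side $x$, Erdős and Graham [6] proved that the waste is $O(x^{7/11})$. After improvements in [3, 10], Bui [1] and McClenagan [7] independently reached $O(x^{3/5})$, a bound first claimed in [4]. Roth and Vaughan [8] proved a lower bound of order $x^{1/2}$ at half-integers. The constructions pass through thin trapezoids. Bui asked how the waste depends on the shape of the container, and made three conjectures about trapezoids. We study this question for all convex containers.

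Throughout, $K$ is compact and convex, with diameter $L$ and minimal width $w\ge w_0$, where $w_0$ is a large absolute constant. Let $\tau$ be the unit tangent of $\partial K$. A pair of unit vectors $u,v$ is *admissible* if its *skew* $\sigma=|u\cdot v|$ is at most $1/2$. Put
$$\varepsilon=\min(|u\cdot\tau|,|v\cdot\tau|),\qquad \Lambda(K;u,v)=\sigma w+\oint_{\partial K}\sqrt{\varepsilon}\,ds .$$
The integral measures how far $K$ is from a parallelogram with normals $u,v$. Fix a pair minimizing $\Lambda(K;u,v)$, let $\Lambda$ be the minimum and $\sigma$ its skew, and define
$$\Phi(K)=\Lambda+\frac{L}{\sqrt w}+L^{3/5}+L^{2/3}\sigma^{1/6}.$$
"Most $\lambda$" means all $\lambda$ in a subset of $[1,2]$ of measure at least $9/10$.

**Theorem 1.** *The following hold with absolute constants.*

*(a) $W(K)\lesssim\Phi(K)$.*

*(b) $\Lambda\lesssim W(K)+L/w+\log L$.*

*(c) If $\sigma$ is not in the interval $(cw^{-1/2},L^{-2/5})$, then $W(\lambda K)\asymp\Phi(K)$ for most $\lambda$. If $\sigma$ is in this interval, then $W(\lambda K)\gtrsim\Lambda+\sigma L$ for most $\lambda$.*

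Some dilates must be excluded, since integer rectangles have no waste. A square has $\Lambda=\sigma=0$, so in that case (c) matches the bound of [1, 7]. The next theorem shows that the exceptional interval is needed. A skew of $C/\sqrt x$ lowers the exponent of the square from $3/5$ to $1/2$.

**Theorem 2.** *Let $\sigma\le1/2$ be the cosine of the acute angle of a parallelogram with sides $a\ge b\ge C\sigma^{-2}$. Its waste is $O(\sigma a)$. If $a=b$, its waste is $\asymp\sigma a$.*

Far from parallelograms there are no exceptions at all.

**Corollary 3.** *Fix $\delta>0$. Suppose that every parallelogram containing $K$ has at least $1+\delta$ times its area, and that $w$ is large in terms of $\delta$. Then*
$$W(K)\asymp_\delta\sqrt{Lw}+L/\sqrt w .$$
*This covers triangles and ellipses of every eccentricity.*

**Corollary 4.** *Consider right trapezoids with height $x\to\infty$ and shorter base $\asymp x^\beta$, whose slanted side has slope $a\asymp x^{-\gamma}$ against the vertical. Assume $a\le1$ and $\beta'=\max(\beta,1-\gamma)>0$.*

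*(i) If $0<\gamma<1$, every such trapezoid has waste $\gtrsim x^{1-\gamma/2}$.*

*(ii) The waste is $O(x^e)$, and is $\asymp x^e$ for most dilates, where*
$$e=\max\Big(1-\frac{\beta'}2,\ 1-\frac\gamma2,\ \beta-\frac12,\ \frac35,\ \frac{3\beta}5\Big).$$

*(iii) If $\gamma>0$ and $0<\beta<1-\gamma$, cut the trapezoid into trapezoids whose bases have ratio between $3/2$ and $2$. Packing these separately loses only a constant factor.*

Parts (i) and (iii) are Conjectures 1 and 3 of [1]. Conjecture 2 is (ii) without the term $3\beta/5$. It is therefore correct except when $1<\beta<5/4$ and $\gamma>2-6\beta/5$.

The packing is built in three steps. Section 3 packs a primitive shape with four curved sides, Section 4 stacks these shapes into bands, and Section 5 lines $\partial K$ with bands. Section 6 proves the lower bounds, and Section 7 deduces the statements above. Sections 3 and 6 contain the main ideas.

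We write $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $\{t\}$ for its fractional part. The letters $c$ and $C$ denote small and large positive constants.

## 2 Summary of Earlier Techniques

The *trivial bound*, given by the square grid, is $W\lesssim1+\text{perimeter}$.

A row of squares wastes $O(\theta)$ if its ends rest on lines within angle $\theta$ of perpendicular to it. Tilting a row of $n$ squares by $\theta$ shortens its horizontal extent by about $n\theta^2/2$. Thus $n\asymp\theta^{-2}$ squares can absorb any fractional part [6].

Tilted rows can meet upright columns along a staircase, at a cost of $O(\theta)$ per step. Bui [1], building on [10], and McClenagan [7] use this to pack certain quadrilaterals whose angles and side lengths are tied together by equations. We use curved staircases, and let rows and columns slide at the same time. This removes the constraints on the sides.

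The lower bounds start from the following lemma of Roth and Vaughan [8], restated in [2, Section 4]. It is stated there for a large square, which gives the half-plane version at once. Angles between squares are taken modulo $\pi/2$.

**Lemma 5.** *In a finite packing of a half-plane, let $S$ be a square, and let $S'$ be another square or the boundary line. Suppose they are at distance at most $1$ and make an angle $\varphi$. Then some disc of radius $2$ containing $S$ contains an uncovered part of the half-plane of area $\gtrsim\varphi$.*

This lemma is summed along paths in [2, 8]. We use it to build an orientation field of bounded variation, as is done for polycrystals [5]. We also use the exponential integral from a classical proof about tilings by rectangles [9].

## 3 A Primitive with Four Curved Sides

In this section $M$ is fixed, implied constants may depend on $M$, and $\theta>0$ is small in terms of $M$. We use the sheared coordinates $(x,\eta)$, where $\eta=y-\theta x$.

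**Proposition 6.** *Let $l,r,b,t$ be $M\theta^2$-Lipschitz functions such that $r-l$ and $t-b$ lie between $20\theta^{-2}$ and $M\theta^{-2}$. Then the region*
$$\Omega=\{l(\eta)\le x\le r(\eta),\ \ b(x)\le\eta\le t(x)\}$$
*satisfies $W(\Omega)\lesssim1/\theta$.*

| Symbol | Meaning |
|---|---|
| $N=2/\theta^2$ | number of tilted squares that change a length by about $1$ |
| $T$, $\chi$ | pattern of tilted squares, and the indicator function of $NT$ |
| $n$, $n'$ | numbers of full columns and rows |
| $k(j)$, $k'(i)$ | numbers of extra squares in row $j$ and column $i$ |
| $\alpha$, $\beta$ | displacement of a square from its index |

### 3.1 Choice of the Tilted Squares

A subset $T$ of a rectangle is a *pattern* if $O(1)$ horizontal and vertical *cuts* divide the rectangle into cells of the following kind. In each cell, $T$ is empty, or everything, or the part on one side of the graph of a monotone bi-Lipschitz function with constants $O(1)$. The lengths of the horizontal and vertical sections of $T$ are its *row sums* and *column sums*. We ignore sections along cuts.

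**Lemma 7.** *Let $8\le a,a'\le M$, and let $p,q$ be $O(1)$-Lipschitz. Some pattern in $[0,a]\times[0,a']$ has row sums congruent to $p$ and column sums congruent to $q$, modulo $1$.*

*Proof.* We first construct a pattern in $[0,3]\times[0,2]$ with row sums $\equiv p$ and all column sums equal to $1$.

Let $A$ be a large integer. For $i=0,1$ and $0\le\zeta\le1$, put $p_i(\zeta)=p(i+\zeta)+A\zeta$. Let $\mathcal G$ be the compact convex set of increasing bijections of $[0,1]$ with difference quotients in $[1/2,2]$.

For $g\in\mathcal G$, the function $\{p_i+g\}$ has slope $A+O(1)$ and takes each value $A+O(1)$ times. Its distribution therefore has density in $[1/2,2]$, so its increasing rearrangement $\mathcal R_ig$ belongs to $\mathcal G$. The map $\mathcal R_i$ is continuous, since uniform convergence of $g$ gives convergence of the distribution functions. Schauder's fixed point theorem gives $g_0,g_1\in\mathcal G$ with $g_i=\mathcal R_ig_{1-i}$.

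Divide $[0,2]^2$ into four unit cells with local coordinates $(\xi,\zeta)$. In column $i$, take
$$\xi<\{p_i(\zeta)+g_{1-i}(\zeta)\}\ \text{ in row } i,\qquad \xi>g_i(\zeta)\ \text{ in row }1-i .$$
The column sums are $1$, by the definition of rearrangement. The row sums in row $i$ are $\equiv p_i$.

Cut $[2,3]\times[0,2]$ into $2A$ horizontal slabs. In alternate slabs take $\xi<1-\{A\zeta\}$ and $\xi>\{A\zeta\}$. This part has column sums $1$ and row sums $\equiv-A\zeta$, which completes the first construction.

After vertical rescaling, we can prescribe the row sums modulo $1$ in a rectangle of width $3$ and any height in $[1,M]$. Its column sums equal half its height. By stacking, the prescribed function may have jumps spaced at least $1$ apart. Use such patterns in
$$[0,3]\times[0,a'/2]\quad\text{and}\quad[a-3,a]\times[a'/2,a'],$$
and transposed ones in
$$[0,a/2]\times[a'-3,a']\quad\text{and}\quad[a/2,a]\times[0,3].$$
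These four rectangles do not overlap. The last two add a known step function to the row sums, and the first two add a known step function to the column sums. Subtract these step functions from $p$ and $q$ in advance. ∎

### 3.2 Description of the Packing

Put the lower left corner of $\Omega$ at the origin. Each of $l,r,b,t$ varies by $O(1)$ near $\Omega$. Choose integers $n,n'$ such that $r-l-n$ and $t-b-n'$ lie between $M$ and $O(1)$ there. The constants $C_1,C_2,C_3$ below are chosen large in that order, and then $\theta$ is taken small.

Given a pattern $T$ in $[0,n/N]\times[0,n'/N]$, let $\chi$ be the indicator function of $NT$, and put
$$R(i,j)=\int_0^i\chi(i',j)\,di',\qquad S(i,j)=\int_0^j\chi(i,j')\,dj' .$$
By Lemma 7, we can choose $T$ so that
$$k(j)=r(j)-l(j)-n+\frac{R(n,j)}N-C_3\theta,\qquad k'(i)=t(i)-b(i)-n'-\frac{S(i,n')}N-C_3\theta \tag{1}$$
are integers. They are nonnegative, bounded, and constant between cuts. Define
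$$\alpha=l(j)+C_2\theta^3i-R/N,\qquad \beta=b(i)+C_2\theta^3j+S/N .$$

Scale the cuts by $N$, and regard the four sides of $[0,n]\times[0,n']$ as cuts too. Both $\alpha$ and $\beta$ are bounded. Between consecutive horizontal cuts, $\alpha$ is $O(\theta^2)$-Lipschitz. The same holds for $\beta$ between consecutive vertical cuts. These bounds do not depend on $C_1,C_2,C_3$.

The squares are indexed by the points $(i,j)\in(\mathbb Z+\frac12)^2$ in $[0,n]\times[0,n']$, with row $j$ extended by $k(j)$ points to the right and column $i$ extended by $k'(i)$ points upwards. An index on a cut is assigned to either adjacent cell. Discard the $O(1)$ indices within a large constant distance of a crossing of two cuts. Place the other squares as follows.

1. Put the centre at $(x,\eta)=(i+\alpha,j+\beta)$.
2. Give the bottom side the Cartesian slope $\theta+C_1\theta^2$ if $\chi=1$, and $-C_1\theta^2$ if $\chi=0$.
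3. Number the columns and rows of cells from $1$. Shift the squares of cell $(i_0,j_0)$ by $15\theta(i_0,j_0)$.
4. In a cell divided by a graph, shift the squares with $\chi=1$ further by $5\theta(\pm1,\pm1)$. Both signs point towards the side on which $T$ lies.

**Lemma 8.** *These squares do not overlap, and they lie in $\Omega$.*

*Proof.* Only indices at bounded distance can give an overlap. After the discarding, two such indices are not separated by both a horizontal and a vertical cut. Each square extends at most $1/2+2\theta$ from its centre in each of the coordinates $x,\eta$.

If a vertical cut separates the indices, their values of $\alpha$ differ by $O(\theta^2)$. The centres then differ in $x$ by at least $1+5\theta-O(\theta^2)$, which suffices. Horizontal cuts are treated using $\beta$ and $\eta$.

Suppose the indices lie in one cell, on opposite sides of its graph. By monotonicity, the index with $\chi=1$ is ahead of the other in at least one coordinate, in the direction of its extra shift. The same estimate applies.

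It remains to consider indices in one cell with the same $\chi$. Unless they are horizontal, vertical or diagonal neighbours, the centres are more than $\sqrt2$ apart. Diagonal neighbours have a common neighbour with the same $\chi$. So the difference of the centres is, up to sign, $\mathbf p$, $\mathbf q$ or $\mathbf p\pm\mathbf q$, where in Cartesian coordinates
$$\mathbf p=\Big(1-\frac{\chi\theta^2}2+C_2\theta^3,\ \theta+O(\theta^2)\Big),\qquad \mathbf q=\Big(O(\theta^2),\ 1+\frac{\chi\theta^2}2+C_2\theta^3+O(\theta^3)\Big).$$
Let $\mathbf e,\mathbf e'$ be the unit vectors along the sides of the squares, pointing right and up. Both $\mathbf p\cdot\mathbf e$ and $\mathbf q\cdot\mathbf e'$ equal $1+C_2\theta^3+O(C_1\theta^3)\ge1$. Moreover,
$$(\mathbf p\cdot\mathbf e',\ \mathbf q\cdot\mathbf e)=\begin{cases}\big(\theta+O(C_1\theta^2),\ -C_1\theta^2+O(\theta^2)\big)&\text{if }\chi=0,\\ \big(-C_1\theta^2+O(\theta^2),\ \theta+O(C_1\theta^2)\big)&\text{if }\chi=1.\end{cases}$$
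In both cases the two entries have opposite signs. Hence each of $\mathbf p,\mathbf q,\mathbf p\pm\mathbf q$ has a component of size at least $1$ along $\mathbf e$ or $\mathbf e'$. The squares do not overlap.

For $0<j<n'$, the function $i+\alpha$ equals $l(j)$ at $i=0$. By (1), it equals $r(j)-C_3\theta+O(C_2\theta)$ at $i=n+k(j)$. On a square of row $j$ we have $\eta=j+O(1)$, which changes $l$ and $r$ by $O(\theta^2)$. All shifts lie between $10\theta$ and $O(\theta)$. So these squares satisfy $l(\eta)\le x\le r(\eta)$.

The squares with $j>n'$ satisfy it too, since their index $i$ is far from $0$ and $n$. The bottom and top sides are treated in the same way. ∎

### 3.3 Analysis of the Wasted Area

The area of $\Omega$ is
$$nn'+\int_0^{n'}(r-l-n)+\int_0^n(t-b-n')+O(1).$$
The number of squares is $nn'+\int_0^{n'}k+\int_0^nk'+O(1)$. When we substitute (1), the terms in $R$ and $S$ cancel, since both $R(n,\cdot)$ and $S(\cdot,n')$ integrate to the area of $NT$. The waste is therefore $C_3\theta(n+n')+O(1)\lesssim1/\theta$. This proves Proposition 6.

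## 4 Packing a Band

**Proposition 9.** *Fix $M$. Let $\theta$ be small, $|\kappa|\le1$, and $H\ge\theta^{-5/2}/M$. Let $\Omega$ be bounded by two lines of slope $\kappa$ at vertical distance $H$, and by two $M\theta^2$-Lipschitz graphs $x=l(y)$, $x=r(y)$ with $30\theta^{-2}\le r-l\le M\theta^{-2}$. Then*
$$W(\Omega)\lesssim H\theta+\theta^{-2}\sqrt{\theta+|\kappa|}.$$

*Proof.* Cut $\Omega$ by lines of slope $\theta$, at vertical spacings between $20\theta^{-2}$ and $40\theta^{-2}$. Apply Proposition 6 between consecutive lines and the trivial bound at the two ends. For every $H$, this gives
$$W(\Omega)\lesssim H\theta+\theta^{-2}. \tag{2}$$

Put $\theta_1=\sqrt{\theta+|\kappa|}$. By (2), we may assume that $\theta_1$ is small. Place the first and last cuts so that each end piece has least vertical thickness about $40\theta_1^{-2}$. Its greatest thickness is $O(\theta_1^{-2}+\theta^{-2}\theta_1^2)=O(\theta^{-2}\theta_1)$. Its two curved sides can therefore be replaced by vertical segments, at a cost of $O(\theta^{-2}\theta_1)$.

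The resulting trapezoid has length $\asymp\theta^{-2}$, and its top and bottom have slopes at most $\theta_1^2$. Cut it vertically into pieces of integer length $\asymp\theta_1^{-3}$. In each piece, stand columns of equal length on the bottom side, leaving a horizontal band of thickness between $30\theta_1^{-2}$ and $40\theta_1^{-2}$.

Each column wastes $O(\theta_1^2)$. The remaining band wastes $O(\theta_1^{-2})$, by (2) with $\theta_1$ in place of $\theta$. There are $O(\theta^{-2}\theta_1^3)$ pieces, so each end wastes $O(\theta^{-2}\theta_1)$. ∎

## 5 Reduction from Packing a Convex Region to Packing Bands

Once axes are chosen, $[0,B]\times[0,H]$ denotes the bounding box of $K$. The left and right walls are $x=l(y)$ and $x=r(y)$. We put $f=r-l$ and $F=\max f$. The function $f$ is concave, $F\ge w$, and
$$HF/2\le\operatorname{area}K\le Lw. \tag{3}$$
We view $\tau$ as a complex number, so $|\tau^4-1|$ is comparable to its angle with the nearest axis.

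In this section $(u,v)$ is any admissible pair, and $\Lambda=\Lambda(K;u,v)$.

**Lemma 10.** *After possibly exchanging $u$ and $v$, the axes with $u=(1,0)$ satisfy $\oint|\tau^4-1|\,ds\lesssim\Lambda$ and $B\lesssim w+\Lambda$. If $\Lambda\le cL$, then also $H\asymp L$ and $F\asymp w$.*

*Proof.* Let $\mathbf d$ be the direction of a diameter. By admissibility, we may assume $|v\cdot\mathbf d|\ge1/2$. The extent of $K$ perpendicular to $\mathbf d$ is at most $2w$. So $\tau$ is within $1/4$ of $\pm\mathbf d$ outside a set of length $O(w)$.

It follows that the set where $|v\cdot\tau|<|u\cdot\tau|$ has length $O(w+\Lambda)$. On this set $|\tau^4-1|\lesssim\varepsilon+\sigma$, and elsewhere $|\tau^4-1|\lesssim\varepsilon$. This proves the first claim. The second follows from $2B=\oint|u\cdot\tau|\,ds$. The last follows from $H\ge\max(w,L-B)$ and (3). ∎

*Proof of Theorem 1(a).* Use these axes, and let $(1,\kappa)$ be perpendicular to $v$, so that $|\kappa|\asymp\sigma$. In this proof the bounding box, walls and slopes refer to the sheared coordinates $(x,y-\kappa x)$. Put $D=\lceil C(\Lambda+L/w)\rceil$.

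By convexity and the definition of $\Lambda$, the following hold at heights in $[D,H-D]$:

- both walls have slope at most $1$;
- both walls lie within $D$ of the sides of the bounding box;
- $\int(\sqrt{|l'|}+\sqrt{|r'|})\lesssim\Lambda$.

The same holds for the top and bottom walls over $[D,B-D]$. We may assume $H>40D$, since otherwise the trivial bound suffices.

*Boxes.* We cover $\partial K$ by boxes whose inner sides have integer coordinates. At each corner use a box of side about $10D$. If $B\le40D$, use instead two end boxes of full width and height about $10D$. By the trivial bound, these boxes cost $O(D)$.

Divide the rest of each wall into ranges. A range at distance $d$ from the nearer end of its side has length $\asymp d$, and there are $O(1)$ ranges for each dyadic size of $d$. Let $a$ be the largest absolute slope on a range. Since slopes are monotone, $d\sqrt a$ is at most a constant times the integral of $\sqrt{|\text{slope}|}$ over the range enlarged by $d/2$. Thus $\sum d\sqrt a\lesssim\Lambda$. By concavity, the chords across the range have length $\gtrsim wd/L$. Put
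$$\theta=\max\Big(\sqrt a,\ C'\sqrt{L/(wd)},\ d^{-2/5},\ d^{-1/3}\sigma^{1/6}\Big).$$
Here $C'$ is large and the constant in $D$ is larger still, so $\theta\le1$.

Cut the range into pieces of length $\asymp\min(d,\theta^{-3})$ and at most $\theta^{-3}$. Along a piece the wall moves by at most $1/\theta$. Give the piece a box whose inner side is at distance between $100\theta^{-2}$ and $200\theta^{-2}$ from the wall.

Boxes on opposite walls are disjoint by the choice of $C'$. Boxes on adjacent walls are disjoint because each stays within $D+200d^{4/5}\le d/2$ of its own side.

*Filling.* Outside the boxes, $K$ is a union of unit cells of the sheared grid. Put an upright unit square at the centre of each cell. These squares form columns and do not overlap. They enter the boxes only across their slanted sides, by at most $|\kappa|$. Leaving this margin empty costs $O(\sigma\theta^{-2})$ for each left or right box. For the top and bottom boxes it costs $O(\sigma B)=O(\Lambda)$ in total.

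Pack the rest of $K$ in each wall box by Proposition 9, or trivially if $\theta\gtrsim1$. The choice of $\theta$ gives
$$\theta^{-2}\sqrt{\theta+\sigma}\lesssim\theta\min(d,\theta^{-3}),$$
so each range costs $O(d\theta)$. Summing over the ranges gives $O(\Lambda+L/\sqrt w+L^{3/5}+L^{2/3}\sigma^{1/6})$. ∎

## 6 Lower Bounds on the Wasted Area

Fix an optimal packing of $K$, and write $W=W(K)$. All coordinates are now Cartesian.

### 6.1 The Orientation Field

For $z\in\partial K$, let $d(z)$ be the area of the set of points within distance $30$ of $z$ that lie in the supporting half-plane at $z$ but not in $K$. Put $\nu=1+\oint d\,ds$.

**Lemma 11.** $\nu\lesssim L/w$.

*Proof.* The region $K$ contains a disc of radius $w/3$. So its inner parallel body at distance $100$ contains a translate of $(1-300/w)K$.

Call $z\in\partial K$ good if some disc of radius $100$ in $K$ passes through $z$. Nearest-point projection maps the good points onto the boundary of the inner body, and does not increase length. The other points of $\partial K$ therefore have total length $O(L/w)$.

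At a good point, $d(z)$ is at most a constant times the angle through which $\partial K$ turns within distance $100$ of $z$. This quantity has integral $O(1)$. ∎

Let $\omega$ be the sum of area measure on the uncovered part of $K$ and the measure $d\,ds$ on $\partial K$. Define
$$\rho(z)=\int(1+|z-z'|)^{-3}\,d\omega(z').$$
The function $\rho$ changes by a bounded factor over bounded distances. Its integrals over $K$, over $\partial K$, and over all sides of all squares are $O(W+\nu)$. Let $\alpha_S$ denote the angle of a square $S$.

**Lemma 12.** *There is a smooth function $\Theta:\mathbb R^2\to\mathbb C$ with $|\Theta|\le1$ such that:*

- *$|\nabla\Theta|+1-|\Theta|\lesssim\rho$ on $K$;*
- *$|\Theta-e^{4i\alpha_S}|\lesssim\rho$ on each square $S$;*
- *$|\Theta-\tau^4|\lesssim\rho+d$ on $\partial K$.*

*Proof.* To each point of $\frac12\mathbb Z^2$ assign $e^{4i\alpha_S}$ for a nearest square $S$. Interpolate with a periodic smooth partition of unity supported in discs of radius $1$. The estimates need proof only at points $z$ where their right sides are small.

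If $z$ is within $10$ of $\partial K$, some boundary point $z'$ within $11$ of $z$ has $d(z')\lesssim\rho(z)$. Use the supporting half-plane at $z'$. Otherwise use any half-plane containing $K$. In both cases, the uncovered area of the half-plane within distance $10$ of $z$ is $O(\rho(z))$.

So every point of $K$ within distance $5$ of $z$ is within $1/4$ of a square. Any two squares within distance $3$ of $z$ are then joined by a bounded chain of squares at consecutive distances at most $1$. By Lemma 5, their angles differ by $O(\rho(z))$. This proves the first two estimates. For the third, apply Lemma 5 also to the supporting half-plane at $z$. ∎

We need one more observation. Since $l'$ increases and $r'$ decreases, the closed intervals with endpoints $l'(y),r'(y)$ meet pairwise. They therefore have a common point $s_0$, and
$$|r'-s_0|+|l'-s_0|=|f'|. \tag{4}$$

**Lemma 13.** *There are axes in which $\oint|\tau^4-1|\,ds\lesssim W+\nu$.*

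*Proof.* On a convex domain with bounded ratio of diameter to width, the trace and Poincaré inequalities give $\oint|\Theta-\bar\Theta|\lesssim\iint|\nabla\Theta|$, where $\bar\Theta$ is the mean. This proves the lemma when $L\le100w$.

Otherwise make a diameter vertical. Then $\oint|\tau^4-1|\lesssim w$, so we may assume $W+\nu\le cw$. On $J=[20w,L-20w]$ the walls have slopes at most $1/10$. Integrating $\nabla\Theta$ along horizontal chords gives $\int_J|f'|\lesssim W+\nu$. By (4), both walls over $J$ have direction $(s_0,1)$, with total error $O(W+\nu)$.

Also $f\ge w/4$ on $J$. The trace inequality therefore applies to the parts of $K$ within height $40w$ of either end. Each of these parts shares boundary arcs of length $\asymp w$ with the walls over $J$. This identifies its mean up to $O((W+\nu)/w)$. Take $(s_0,1)$ as the new vertical direction. ∎

### 6.2 Rows and Columns of an Arbitrary Packing

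Fix axes, a boundary weight $g\ge0$, and a number
$$V\ge W+\nu+\oint(|\tau^4-1|+g)\,ds .$$
We shall use $g=0$ and $g=\sqrt\varepsilon$. Let $m$ be the sum of four measures:

- uncovered area;
- $\rho\,dx\,dy$ on $K$;
- $\rho\,ds$ on the sides of the squares;
- $(\rho+|\Theta-1|+|\tau^4-1|+g)\,ds$ on $\partial K$.

Then $m(K)\lesssim V$. Integration along chords gives
$$\int\sup_y|\Theta-1|\,dx+\int\sup_x|\Theta-1|\,dy\lesssim V, \tag{5}$$
where the suprema are taken within $K$. Put $D=CV$. At heights in $[D,H-D]$ the walls have slopes at most $1$, and $K$ contains $[D,B-D]\times[D,H-D]$.

Let $\psi$ be a fixed smooth function of $\Theta$, bounded by $1/10$ and equal to $\tan(\frac14\arg\Theta)$ for $\Theta$ near $1$. Thus $|\psi|\lesssim|\Theta-1|$ and $|\nabla\psi|\lesssim\rho$.

The *row* with *label* $y\in[2D,H-2D]$ is the curve of slope $\psi$ that starts at $(l(y),y)$. By (5), its height changes by at most $D$, so it ends on the right wall. The rows with labels in an interval $I$ form a *tube*, whose $m$-measure we denote by $m(I)$. Disjoint intervals give disjoint tubes.

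*Columns* start on the bottom wall and satisfy $dx/dy=-\psi$. Everything said about rows applies to them. For a point $z$ in a nearly upright square, let $X(z)$ and $Y(z)$ be its distances from the left and bottom sides of that square.

**Lemma 14.** *Let $I$ be an interval of labels with $m(I)\le\mu|I|$.*

*(i) For labels $y_1,y_2\in I$, the heights of the two rows differ by $y_2-y_1+O(m(I))$. This holds at any common abscissa and at the right ends.*

*(ii) Fix $\delta>0$ and let $\mu$ be small enough. Outside a set of labels of measure $\delta|I|$, the rows are* regular*, in the following sense. The constants multiplying $\mu$ may depend on $\delta$.*

- *Along the row, $|\Theta-1|+\rho\lesssim\mu$, and the derivative of the height with respect to the label is $\asymp1$.*
- *The arclength from the left end to a point $z$ in a square is $X(z)+O(\mu)$ modulo $1$.*
- *The total length is $O(\mu)$ modulo $1$.*

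*(iii) Let $E=\int(\sqrt{1+\psi^2}-1)\,dx$, taken along a row from its left end. For two regular rows, the values of $E$ at a common abscissa, or at the right ends, differ by $O(\mu\,m(I))$.*

*Proof.* At a common abscissa, the slopes of two rows differ by $O(\int\rho\,dy)$, the integral being taken between them. Their left ends differ in abscissa by $O(m(I))$, and so do their right ends. Integration in $x$ gives (i). It also gives (iii), because $\sqrt{1+\psi^2}$ has derivative $O(\mu)$ where $|\psi|\lesssim\mu$.

For (ii), the derivative of the height with respect to the label is
$$(1-\psi l')\exp\int\partial_y\psi\,dx,$$
where the first factor is evaluated at the left end. This is $\asymp1$ until $\int\rho\,dx$ reaches $1$. A change of variables up to that point gives
$$\int_I\min\Big(1,\int_{\text{row}}\rho\,dx\Big)dy\lesssim m(I).$$
So, outside a small proportion of labels, $\int_{\text{row}}\rho\lesssim\mu$, and $\rho+|\Theta-1|\lesssim\mu$ at the left end. These rows have the first property. By the same change of variables, all but a small proportion of them have uncovered length $O(\mu)$.

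Suppose such a row meets the top or bottom side of a square $S$. At the meeting point, the derivative of the label along that side is $O(|\psi-\tan\alpha_S|)=O(\rho)$. Integrating over all sides within the tube, we see that these labels have total measure $O(m(I))=O(\mu|I|)$. Discard them.

A remaining row crosses each square it meets from the left side to the right side, with $dX/ds=1+O(\rho)$. The two congruences follow. ∎

### 6.3 Waste Forced by the Shape

**Proposition 15.** *We have $\Lambda\lesssim W+\nu+\log L$. For a quadrilateral, the term $\log L$ can be omitted.*

*Proof.* Use the axes of Lemma 13, with $g=0$ and $V\asymp W+\nu$. At every height, one wall has absolute slope at least $|s_0|$. Hence
$$\min(1,|s_0|)\,H\lesssim V. \tag{6}$$
We claim that
$$\int_0^H\min(1,|f'|)^{1/2}\,dy\lesssim V+\log L. \tag{7}$$

The heights with $|f'|\ge2$ have measure $O(V)$. Those with $|f'|\lesssim L^{-2}$ contribute $O(1)$. For each remaining dyadic $a\le1$, consider the interval on which $a\le f'<2a$. Negative slopes are treated symmetrically.

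Remove a length $3D$ from both ends of this interval. In total this changes (7) by $O(D\sum\sqrt a)=O(V)$. If less than $a^{-1/2}$ remains, the remainder contributes $O(1)$. These contributions give the term $\log L$, and a quadrilateral has only $O(1)$ of them.

Otherwise cut the remainder into intervals $I$ of length $h$, where $a^{-1/2}\lesssim h\le c/a$. We show that
$$h\sqrt a\lesssim m(I)+|s_0|h. \tag{8}$$
We may assume that $\mu=m(I)/h$ is small. Choose regular labels $y_1,y_2$ in the first and last thirds of $I$. Let $y_1',y_2'$ be the heights of the right ends of their rows. By Lemma 14, the lengths of the two rows differ by
$$\int_{y_1'}^{y_2'}(r'-s_0)+\int_{y_1}^{y_2}(s_0-l')+O\big((|s_0|+\mu)\mu h\big).$$
Both integrands lie in $[0,2a]$. They are decreasing and their sum is at least $a$, so one of them is at least $a/2$ throughout. The two integrals therefore have sum $\asymp ah$, and this sum is at most $1/2$.

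The difference of the lengths is within $O(\mu)$ of an integer. Hence $ah\lesssim\mu+(|s_0|+\mu)\mu h$. Since $ah\gtrsim\sqrt a$, this gives (8). Whenever labels exist we have $|s_0|\le1$, so summing (8) and using (6) proves (7).

Let $u$ be the unit normal to $(s_0,1)$ if $|s_0|\le1/10$, and let $u=(1,0)$ otherwise. Consider the part of $\partial K$ within $45^\circ$ of vertical. The integral of $|u\cdot\tau|^{1/2}$ over it is $O(V+\log L)$, by (4) and (7) in the first case and by (6) in the second. Choose $v$ in the same way using vertical chords. The pair is admissible, and (6) and its analogue give $w|u\cdot v|\lesssim V$. ∎

Together with Lemma 11, this proves Theorem 1(b).

### 6.4 Waste Forced by Fractional Parts

Now let $(u,v)$ be any admissible pair with $u=(1,0)$, and take $g=\sqrt\varepsilon$. Let $(1,\kappa)$ be perpendicular to $v$, and let $y=b(x)$ be the bottom wall.

Fix a small absolute constant $c_0$. For $0<\theta\le c_0$, put $h=1/\theta$ and $\theta'=\theta+\sigma$. Partition the row labels and the column labels into intervals of length $h$. Call such an interval *cheap* if it is at least $5D+5h$ from both ends of its side of the bounding box, and
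$$m(I)\le c_0h\sqrt\theta\ \text{ for rows},\qquad m(I)\le c_0h\sqrt{\theta'}\ \text{ for columns}.$$
The next lemma says that a tilt which matches neither wall can rarely occur where two cheap tubes cross.

**Lemma 16.** *Suppose $\sigma\notin[\theta/100,100\theta]$. The points with $\theta\le|\Theta-1|<2\theta$ that lie in both a cheap row tube and a cheap column tube have total area $O(V\theta^{-2})$.*

*Proof.* Take cheap intervals $I$ of rows and $I'$ of columns. By Lemma 14, their tubes are nearly parallel to the axes and have thickness close to $h$. Their intersection lies well inside an upright square $Q\subset K$ of side $6h$. These squares have bounded overlap. It therefore suffices to bound the area in $Q$ by $O(m(Q)h^2)$, and we may assume $m(Q)\le c_0$.

By Poincaré's inequality, $\iint_Q|\Theta-e^{4i\alpha}|\lesssim h\,m(Q)$ for some $|\alpha|\le\pi/4$. If $|e^{4i\alpha}-1|\notin[\theta/2,4\theta]$, Markov's inequality gives the required bound. Otherwise
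$$|\alpha|\asymp\theta,\qquad|\tan\alpha-\kappa|\asymp\theta'.$$
We show that this case is impossible.

*Step 1: the packing is nearly parallel in $Q$.* With suprema taken over $Q$,
$$\int\sup_y|\Theta-e^{4i\alpha}|\,dx+\int\sup_x|\Theta-e^{4i\alpha}|\,dy\lesssim c_0. \tag{9}$$
Let $(x^*,y^*)$ be coordinates rotated by $\alpha$. By (9), inside $Q$ the coordinate $y^*$ varies by $O(c_0)$ along each row, and $x^*$ varies by $O(c_0)$ along each column.

Let $\varphi_S$ be the angle of a square $S\subset Q$ with these axes. On $S$ we have $\varphi_S\lesssim|\Theta-e^{4i\alpha}|+\rho$. The product of the two integrals in (9) bounds $\iint_Q|\Theta-e^{4i\alpha}|^2$, so $\sum\varphi_S^2\lesssim c_0^2$. Also $\sum\varphi_S\lesssim c_0$ when the sum is over the squares meeting one line parallel to a rotated axis.

*Step 2: choice of two rows and two columns.* The weight $\sqrt\varepsilon$ and the monotonicity of slopes give $|l'|\lesssim c_0^2\theta$ on the middle half of $I$. They also give $|b'-\kappa|\lesssim c_0^2\theta'$ on the middle half of $I'$. Since $\int_{I'}|b'|\lesssim m(I')$, we get $\sigma\lesssim c_0\sqrt{\theta'}$, and hence $\theta'\lesssim c_0$.

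In the middle half of $I'$, choose an interval $I''$ of length $h'\asymp1/\theta'$ with $m(I'')\lesssim c_0h'\sqrt{\theta'}$. Choose $y_1,y_2$ uniformly at random in the middle half of $I$, and $x_1,x_2$ uniformly at random in $I''$. Let $z_{pq}$ be the crossing of column $x_p$ and row $y_q$.

Fix a small absolute constant $\delta_0$, with $c_0$ small in terms of $\delta_0$. With probability $1-O(\delta_0)$:

- the rows are regular for $I$, and the columns are regular for $I''$;
- $\|(y_2-y_1)\tan\alpha\|\ge\delta_0$ and $\|(x_2-x_1)(\tan\alpha-\kappa)\|\ge\delta_0$;
- each $z_{pq}$ lies in a square, at distance at least $\delta_0$ from its sides.

For the last property, the map from regular labels to crossings has Jacobian $\asymp1$, and the unsuitable crossings fill an area $O(\delta_0hh'+c_0)$. Fix such a choice, ordered so that $x_1<x_2$ and $y_1<y_2$.

The arclength along row $y_q$ up to a point of abscissa $x$ is $x-l(y_q)+E$. The abscissae of $z_{12}$ and $z_{11}$ differ by $-(y_2-y_1)\tan\alpha+O(c_0)$. The values of $l$ differ by $O(c_0^2)$, and the values of $E$ differ by $O(c_0^2)$, by Lemma 14(iii). The same calculation applies to the columns, with $b(x_2)-b(x_1)=\kappa(x_2-x_1)+O(c_0^2)$. So, modulo $1$,
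$$\begin{aligned}X(z_{12})-X(z_{11})&\equiv-(y_2-y_1)\tan\alpha+O(c_0),\\ Y(z_{21})-Y(z_{11})&\equiv(x_2-x_1)(\tan\alpha-\kappa)+O(c_0).\end{aligned} \tag{10}$$

*Step 3: an exponential integral.* The points $z_{pq}$ are within $O(c_0)$ of the corners $(x_p^*,y_q^*)$ of a rectangle $R$ with sides longer than $10$. Write $\mathrm e(t)=e^{2\pi it}$. We compute $\iint_R\mathrm e(x^*+y^*)$ square by square.

The uncovered part contributes $O(c_0)$. A square inside $R$ contributes $O(\varphi_S^2)$, since its integral is a product of two factors that are each $O(\varphi_S)$. Rotate each square meeting $\partial R$ about its centre until it is parallel to $R$. By Step 1, the total error is $O(c_0)$. A rotated square contributes zero unless it contains a corner of $R$.

Let $\xi_q$ be the value of $\mathrm e(x^*)$ on the left side of the rotated square at $z_{1q}$. By Lemma 14(ii), the square at $z_{2q}$ gives the same value up to $O(c_0)$. Define $\zeta_p$ likewise, using $\mathrm e(y^*)$ and the bottom sides of the corner squares on column $x_p$. After multiplying by $(2\pi i)^2$, we obtain
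$$\sum_{p,q}(-1)^{p+q}\,\mathrm e(x_p^*)\,\mathrm e(y_q^*)=\sum_{p,q}(-1)^{p+q}\big(\mathrm e(x_p^*)-\xi_q\big)\big(\mathrm e(y_q^*)-\zeta_p\big)+O(c_0).$$
This simplifies to $(\xi_2-\xi_1)(\zeta_2-\zeta_1)=O(c_0)$. By (10), both factors have size $\gtrsim\delta_0$. This is a contradiction. ∎

**Proposition 17.** *Suppose $\|f(y)\|\ge\delta$ on a set of heights of measure at least $\delta H$. Put $\Psi=H^{3/5}+H^{2/3}\sigma^{1/6}$. With constants depending on $\delta$,*
$$V\gtrsim H/\sqrt F\qquad\text{and}\qquad V\gtrsim\min(\sigma H,\Psi).$$
*If $\sigma^2F$ is small enough, then $V\gtrsim\Psi$.*

*Proof.* We may assume that $\mu=V/H$ is small. The weight $\sqrt\varepsilon$ and monotonicity give $|r'|\lesssim\mu^2$ at heights at least $\delta H/8$ from both ends.

Apply Lemma 14 to the interval of all labels. There is a set $G$ of regular labels, of measure $\gtrsim H$, which are at least $\delta H/4$ from both ends and satisfy $\|f\|\ge\delta$. A row from height $y$ to height $y'$ has length $f(y)+r(y')-r(y)+E$. This length is nearly an integer, so along every row of $G$
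$$1\lesssim\mu^2\int|\Theta-1|\,dx+\int|\Theta-1|^2\,dx. \tag{11}$$
The row has length $O(F)$, and $|\Theta-1|\lesssim\mu$ on it. Thus $\mu^2F\gtrsim1$, which is the first claim.

For the other claims, we may assume $V\le cH^{2/3}$, so that $\mu^2V$ is small. We may also assume that either $\sigma\ge C\mu$ or $\sigma^2F$ is small. By (5) and (11), each row of $G$ has $\int|\Theta-1|^2dx\gtrsim1$. In particular $\mu V\gtrsim1$.

Let $C'$ be a large constant. Two kinds of points contribute only a small part of this integral:

- Points with $|\Theta-1|\le2C'\mu^2$ contribute $O(C'\mu^2V)$.
- Points with $|\Theta-1|\in[\sigma/100,200\sigma]$ do not occur if $\sigma\ge C\mu$. In any case they contribute $O(\sigma^2F)$.

So we need only the dyadic levels $\theta$ with $C'\mu^2\le\theta\lesssim\mu$ to which Lemma 16 applies.

At such a level, the row labels outside cheap intervals have measure $O(D+h+V/\sqrt\theta)$. This is $O(V/\sqrt\theta)$, since $\mu V\gtrsim1$. The sum over all levels is $O(H/\sqrt{C'})$. Remove all these labels from $G$; its measure is still $\gtrsim H$.

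At any height, the points outside cheap column tubes have total length $O(h+V/\sqrt{\theta'})$, by Lemma 14(i). By (5), level $\theta$ occurs only at a set of heights of measure $O(V/\theta)$. Together with Lemma 16, this shows that the points of level $\theta$ on rows of $G$ have area
$$O\Big(\frac{V^2}{\theta\sqrt{\theta+\sigma}}+\frac V{\theta^2}\Big).$$
Multiply by $\theta^2$ and sum over the levels. We obtain
$$H\lesssim\frac{V^2\mu}{\sqrt{\mu+\sigma}}+V\log H .$$
The last term is negligible. So $V^3\gtrsim H^2\sqrt{V/H+\sigma}$, which gives $V\gtrsim\Psi$. ∎

## 7 Proofs of the Main Results

*Proof of Theorem 1(c).* If $\Lambda\ge cL$, part (b) suffices. Otherwise use the axes of Lemma 10.

For $y$ in the middle half of $[0,H]$ we have $f(y)\ge w/4$. So the set of $\lambda\in[1,2]$ with $\|\lambda f(y)\|<1/100$ has measure at most $3/100$. By Markov's inequality, most $\lambda K$ satisfy the hypothesis of Proposition 17 with $\delta=1/100$.

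By Lemma 10 and part (b), we may take $V\asymp W(\lambda K)+L/w+\log L$. Then $V\gtrsim\Lambda+L/\sqrt w$. As $w\ge w_0$, the terms $L/w+\log L$ can be absorbed, and $V\asymp W(\lambda K)$.

Finally, $\sigma H\gtrsim\Psi$ when $\sigma\ge L^{-2/5}$, and $\sigma H\lesssim\Psi$ otherwise. Proposition 17 now gives each case of (c). ∎

The same proof works for any admissible pair with $\Lambda(K;u,v)\lesssim\Lambda$. It also works for each individual $K$ that satisfies the hypothesis of Proposition 17.

*Proof of Theorem 2.* Make two sides vertical, so that the other two have slope $\theta\asymp\sigma$. By the trivial bound, we may assume that $\theta$ is small.

Cut off strips of thickness about $30\theta^{-2}$ along two adjacent sides. Choose them so that the remaining parallelogram has integer width, and vertical sides $\theta$ longer than an integer. Columns fill this parallelogram, wasting $\theta$ each. The strips split into $O(a\theta^2)$ regions covered by Proposition 6. The total waste is $O(a\theta)$.

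For a rhombus, $\oint|\tau^4-1|\,ds\gtrsim\sigma a$ in every choice of axes. Lemmas 11 and 13 give the lower bound. ∎

*Proof of Corollary 3.* Take $u,v$ perpendicular and parallel to a diameter. The Cauchy–Schwarz inequality gives $\Lambda\lesssim\sqrt{Lw}$. Since $L^{2/3}\le L^{3/4}\le\sqrt{Lw}+L/\sqrt w$, Theorem 1(a) gives the upper bound.

Let $P$ be the circumscribed parallelogram whose normals are the minimizing pair. Use sheared coordinates $(x,\eta)$ along its sides. Traverse a corner arc of $K$ starting from its steep end. By convexity, the area between the arc and the corner is
$$\iint_{s<s'}|\dot x(s)|\,|\dot\eta(s')|\,ds\,ds'\le\Big(\int\sqrt{|\dot x\dot\eta|}\,ds\Big)^2 .$$
Hence
$$\operatorname{area}(P\setminus K)\lesssim\Lambda^2, \tag{12}$$
and so $\Lambda\gtrsim_\delta\sqrt{Lw}$.

It remains to check the hypothesis of Proposition 17. The region $K$ lies in a parallelogram of area $HF$, so $\int(F-f)\gtrsim_\delta HF$. By concavity, $f$ is monotone with $|f'|\gtrsim_\delta F/H$ on an interval of length $\gtrsim_\delta H$. On this interval, the preimages of consecutive intervals of length $1/2$ have monotone lengths, each $O_\delta(H/F)$. For large $w$, it follows that $\|f\|\ge1/4$ on at least a third of the interval. ∎

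*Proof of Corollary 4.* The two legs make an angle $\asymp a$, which is at most $45^\circ$. So for any admissible pair, one leg has $\varepsilon\gtrsim a$. Thus $\Lambda\asymp x\sqrt a$, and the coordinate axes attain this order with $\sigma=0$.

The longer base is $F\asymp x^{\beta'}$. Also $L\asymp\max(x,F)$ and $w\asymp\min(x,F)$. Theorem 1, applied with the coordinate axes, gives (ii).

Now let $0<\gamma<1$. If $F\ge x$, then $d$ vanishes away from the vertices, so $\nu\lesssim1$. Proposition 15 gives (i).

If $F\le x$, the linear function $f$ ranges over an interval of length $ax\to\infty$. So Proposition 17 applies to every such trapezoid, and
$$W\asymp x\sqrt a+x/\sqrt F+x^{3/5}. \tag{13}$$
This completes (i).

In (iii), $F\asymp ax$, and the heights $x_j$ of the pieces decrease geometrically up to constant factors. The piece of height $x_j$ has width $\asymp ax_j$, so it wastes $O(x_j\sqrt a+\sqrt{x_j/a}+x_j^{3/5})$. The sum is at most a constant times (13). ∎

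## 8 Discussion

### 8.1 Shapes That Pack Well

By (12) and Theorem 1(b), every convex region differs from a parallelogram by an area $O((W(K)+L/w+\log L)^2)$. Small waste therefore forces the container to be nearly a parallelogram.

Theorem 1(c) shows that most dilates of any convex region waste $\gtrsim\sqrt L$. Theorem 2 shows that this order is attained, by rhombi of skew $C/\sqrt L$.

### 8.2 Limitations

Theorem 1 leaves the typical order undetermined only when $cw^{-1/2}<\sigma<L^{-2/5}$ and $\Lambda<L^{3/5}$. In that case the order lies between $\Lambda+\sigma L$ and $L^{3/5}$. For exact parallelograms with $\sigma\ge Cw^{-1/2}$, Theorem 2 shows that the lower value is correct. Treating all curved regions in this range seems to require a version of Proposition 6 for sides steeper than $\theta^2$.

We have also not described the exceptional dilates, for which most chords have nearly integer length.

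## 9 Conclusion

Outside one range of small skews, the typical waste of a convex region has order
$$\Lambda+L/\sqrt w+L^{3/5}+L^{2/3}\sigma^{1/6}.$$
This determines the order for triangles, ellipses and right trapezoids, and settles the three conjectures of [1]. The remaining range of skews, and non-convex containers, are left open.
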